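\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\bI}{\mathbf I}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[P\'olya's conjecture in a narrow band]{P\'olya's conjecture for domains in a narrow band around a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper proves P\'olya's eigenvalue conjecture, with both Dirichlet and Neumann conditions, for domains in $\R^N$, $N\ge2$, obtained by compressing a fixed $C^3$ domain into a sufficiently narrow band around a smooth hypersurface. Corners are allowed, and no symmetry, product structure or tiling property is assumed. In particular, the conjecture holds for thin tubular neighborhoods of every closed hypersurface and for a suitable affine image of every bounded $C^3$ domain. It also holds on a non-empty open set of domains in every isotopy class. The Laplacian in the band is treated as a perturbation of a product operator. The main step is a two-term estimate for the spectral function which is uniform in the frequency and in the band width.
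\end{abstract}

\maketitle

\section{Introduction}
Counting the eigenvalues of the Laplacian is a basic task in the study of vibrating membranes, cavity radiation and confined fermions, see \cite{FLW,Ivrii100}. For a bounded domain $\Omega\subset\R^N$, let $\cN^-(\lambda)$ and $\cN^+(\lambda)$ be the numbers of Dirichlet and Neumann eigenvalues not exceeding $\lambda^2$. By Weyl's law both behave like $W_N|\Omega|\lambda^N$ for large $\lambda$, where $(2\pi)^NW_N$ is the volume of the unit ball in $\R^N$. In 1954 P\'olya \cite{Polya54} conjectured that
\begin{equation}\label{Polya}
\cN^-(\lambda)\le W_N|\Omega|\lambda^N\le \cN^+(\lambda)\qquad\text{for all }\lambda>0 .
\end{equation}
For general domains these inequalities are known with worse constants \cite{LiYau,Kroger}.

The existing proofs of \eqref{Polya} use an exact structure of the domain. One approach is based on tilings \cite{Polya61,Kellner,FS,JL}, another on Cartesian products \cite{Laptev,HW}, and a third on separation of variables in balls, sectors and annuli \cite{FLPS,FLPS2}. A small perturbation of the boundary destroys each of these structures. To our knowledge, \eqref{Polya} has not been established for any smooth domain without rotational symmetry, and it has been open whether it holds on some open set of domains.

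The present paper proves \eqref{Polya} for domains which are thin in one direction. We take a smooth hypersurface $\Gamma$ and an arbitrary bounded $C^3$ domain in $\Gamma\times\R$, possibly with corners, and compress it along the normals into a band of half-width $d$ around $\Gamma$. Theorem~\ref{ThMain} shows that for small $d$ both inequalities hold at all frequencies, with a margin of order $\lambda^{N-1}$. The thickness may vary and may vanish at the rim, and the topology is unrestricted. For smooth boundaries the conclusion persists under $C^3$-small perturbations. The conjecture for domains which are not thin is not resolved here.

Our starting point is the extension introduced by Olshanskii and Safin \cite{OS} for a numerical purpose. They replace a surface equation by a uniformly elliptic equation in a narrow band, whose natural boundary condition is the ordinary Neumann one and whose coefficients differ from those of the Laplacian by $O(d)$. We use this construction in the opposite direction. The extended operator is the Laplacian of a product, and we regard the Euclidean Laplacian as its perturbation. Tangential translations are then approximate symmetries, and both boundary conditions can be removed by reflection along the normals. These two facts control the spectrum at arbitrarily high frequencies, without a parametrix.

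Section~\ref{s_prel} fixes the notation. In section~\ref{s_thin} we discuss earlier work and compare a thin domain with a product. Section~\ref{s_torus} treats a model problem on a torus. The counting function is estimated in section~\ref{s_count}, which ends with the main theorem. Examples are given in section~\ref{s_ex} and concluding remarks in section~\ref{s_concl}.

\section{Preliminaries}\label{s_prel}
Throughout, $N\ge2$ and $m=N-1$. Let $\Omega\subset\R^N$ be a bounded Lipschitz open set, and let $P$ be the square root of its Dirichlet or Neumann Laplacian. The superscripts $-$ and $+$ refer to the Dirichlet and Neumann cases and are omitted in statements valid for both. Denote by $\lambda_k$ and $u_k$ the eigenvalues and orthonormal eigenfunctions of $P$. We write
\[
f(P)(x,x)=\sum_k f(\lambda_k)|u_k(x)|^2,\qquad e(x,\lambda)=\sum_{\lambda_k\le\lambda}|u_k(x)|^2,
\]
so that $\cN(\lambda)=\int_\Omega e(x,\lambda)\,dx$. The Dirichlet heat kernel is dominated by the free one, and hence
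\begin{equation}\label{heat}
e^-(x,\lambda)\le C\lambda^N,\qquad C=C(N).
\end{equation}

The Fourier transform is normalized by $f(r)=\int\hat f(s)e^{isr}ds$. We say that $f$ has \emph{type} $t$ if it is an even Schwartz function and $\hat f$ is supported in $[-t,t]$. Set
\[
\langle f\rangle=(2\pi)^{-N}\int_{\R^N}f(|\xi|)\,d\xi,\qquad K_\Omega[f](x)=f(P)(x,x)-\langle f\rangle .
\]
The integrals of $K_\Omega[f]$ and $|K_\Omega[f]|$ over a set $Q$ do not change if $(\Omega,Q,f)$ is replaced by $(t^{-1}\Omega,t^{-1}Q,f(\cdot/t))$.

We have $f(P)=\int\hat f(s)\cos(sP)\,ds$, and waves propagate with unit speed under both boundary conditions. This gives the standard \emph{locality principle}, cf.\ \cite{CGT}: if $f$ has type $t$, then $f(P)(x,x)$ depends only on the isometry class, with the boundary condition, of a neighborhood of the closed intrinsic ball of radius $t$ about $x$. The principle applies equally to Riemannian manifolds with boundary and to unbounded domains. In particular,
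\begin{equation}\label{interior}
K_\Omega[f](x)=0\quad\text{if $f$ has type $t$ and }\dist(x,\partial\Omega)>t .
\end{equation}

Let $\Gamma\subset\R^N$ be a smooth embedded hypersurface with a unit normal field $\bn$. Only a compact part of $\Gamma$ will be used. Near this part each point has a unique representation $x=\bp(x)+\phi(x)\bn(\bp(x))$, where $\bp(x)\in\Gamma$ and $\phi$ is the signed distance. Let $\bH=\nabla^2\phi$ and $\mu=\det(\bI-\phi\bH)$. With $\tilde v(p,z)=v(p+z\bn(p))$, the transformation formulas behind the extension in \cite{OS} read
\begin{equation}\label{product}
\begin{aligned}
\int\mu\,(\bI-\phi\bH)^{-2}\nabla v\cdot\nabla v\,dx&=\iint\big(|\nabla_\Gamma\tilde v|^2+|\partial_z\tilde v|^2\big)\,dp\,dz,\\
\int\mu\,v^2\,dx&=\iint\tilde v^2\,dp\,dz ,
\end{aligned}
\end{equation}
where the integrals are taken over corresponding sets. For $|\phi|<d$ we have $\mu=1+O(d)$ and $\bI-\phi\bH=\bI+O(d)$.

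A \emph{chart of size $(R,h)$ and distortion $\delta$} for $\Omega$ is an injective $C^3$ map $\Psi:[-R,R]^m\times[0,h]\to\overline\Omega$ such that $\Psi(y,0)\in\partial\Omega$, $\Psi(y,z)\in\Omega$ for $0<z<h$, and the metric $g=\nabla\Psi^T\nabla\Psi$ satisfies $\|g-\bI\|_{C^2}\le\delta$. The chart is \emph{two-sided} if also $\Psi(y,h)\in\partial\Omega$.

\section{Thin domains}\label{s_thin}
This section recalls what is known about \eqref{Polya} for thin domains and introduces the class of domains we study.

\subsection{Review of results}
Laptev \cite{Laptev} showed that the Dirichlet inequality passes from a domain of dimension at least two to its product with any other domain. Freitas and Salavessa \cite{FS} treated thin cylinders and thin sectors of domains of revolution, which tile a fixed domain. The result closest to ours is due to He and Wang \cite{HW}. They proved \eqref{Polya} for products $(a\Omega_1)\times\Omega_2$ with small $a$, and allowed the second factor to be a Riemannian manifold. By \eqref{product}, the extended operator of \cite{OS} is of this product form. Frank and Larson \cite{FL} studied Riesz means of eigenvalues on collapsing convex sets.

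A curved band is not a product, and the min--max principle does not bridge the difference. Changing the coefficients by $O(d)$ in a domain of volume $O(d)$ may change the counting function by $O(d^2\lambda^N)$. The margin in \eqref{Polya} for the product is of order $\lambda^{N-1}$, so the comparison is lost for $\lambda\gg d^{-2}$.

For a fixed smooth domain, Seeley \cite{Seeley} proved that the remainder in Weyl's law is $O(\lambda^{N-1})$. Ivrii \cite{Ivrii} found the second term when the periodic billiard trajectories have measure zero. This gives \eqref{Polya} beyond a threshold which depends on the domain. We need uniformity in $d$, and we make no hypothesis on periodic trajectories.

Several tools below are borrowed. The Tauberian method based on the wave equation is classical, see \cite{Hormander}. Rescaling near the boundary, dyadic decomposition in time and the use of tangential propagation come from the work of Seeley and Ivrii \cite{Seeley,Ivrii,Ivrii100}. Reflection to a closed manifold with a Lipschitz metric was used by Smith and Sogge \cite{SS}. The multiplier in Lemma~\ref{L_count} is of Rellich type, and the trace identity in Lemma~\ref{L_cancel} is related to the sum rules of Harrell and Stubbe \cite{HS}.

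\subsection{Comparison with a product}
We call a non-empty, relatively compact open subset $\omega$ of $\Gamma\times(-1,1)$ a \emph{profile} if
\[
\omega=\{F_1>0,\dots,F_J>0\},\qquad F_j\in C^3(\Gamma\times\R),
\]
and at each point of $\partial\omega$ the gradients of those $F_j$ which vanish there are linearly independent. The case $J=1$ covers all domains with $C^3$ boundary. For small $d>0$ define
\begin{equation}\label{Omega_d}
\Omega_d=\{\,p+d\,s\,\bn(p)\,:\,(p,s)\in\omega\,\}.
\end{equation}

The function $F=F_1\cdots F_J$ is positive in $\omega$ and vanishes on $\partial\omega$. Therefore a connected subset of $\{F>0\}$ which meets $\omega$ lies in $\omega$. Taking the vanishing $F_j$ as local coordinates, we see that $\omega$ is Lipschitz and that
\begin{equation}\label{Fint}
\int_\omega F^{-3/4}\,dp\,ds<\infty .
\end{equation}
Let $\Gamma_0$ be the projection to $\Gamma$ of the compact set $\partial\omega\cap\{\partial_sF=0\}$. It consists of critical values of the projections of the faces of $\omega$, and of projections of points on edges. By Sard's theorem it has measure zero. Thus its open $\sigma$-neighborhood $\Gamma_\sigma$ in $\Gamma$ satisfies $|\Gamma_\sigma|\to0$ as $\sigma\to0$.

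Low frequencies are handled directly by \eqref{product}.

\begin{lemma}\label{L_low}
There are $c_0\in(0,1)$ and $c>0$ such that, for small $d$ and $0<\lambda\le c_0/d$, the counting functions of $\Omega_d$ satisfy
\[
\cN^-(\lambda)=0,\qquad \cN^+(\lambda)\ge W_N|\Omega_d|\lambda^N+c\lambda^m .
\]
\end{lemma}
\begin{proof}
The Poincar\'e inequality on $(-d,d)$ and \eqref{product} give $\lambda_1^-\ge(1-Cd)\pi/(2d)>1/d$. Next choose a small disc $U\subset\Gamma$ and an interval $I$ with $U\times I\subset\omega$. For $v\in H^1_0(U)$ consider the normal extension $v\circ\bp$ to $\Omega_d$. By \eqref{product}, its Rayleigh quotient is at most $C$ times that of $v$ on $U$. The min--max principle, Weyl's law for $U$ and the bound $\cN^+\ge1$ yield $\cN^+(\lambda)\ge2c\lambda^m$ for all $\lambda>0$, with $c$ independent of $d$. It remains to note that $W_N|\Omega_d|\lambda^N\le Cc_0\lambda^m$ and to take $c_0$ small.
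\end{proof}

Away from $\Gamma_0$ the domain looks locally like the slab $\Sigma=\R^m\times(0,1)$. Below, $c_\sigma$ and $C_\sigma$ denote positive constants which depend on $\Gamma$, $\omega$ and $\sigma$ only.

\begin{lemma}\label{L_sheets}
Let $\sigma,\delta>0$ and $R\ge1$. For sufficiently small $d$, the set $\Omega_d'=\{x\in\Omega_d:\bp(x)\notin\Gamma_\sigma\}$ is a disjoint union of at most $C_\sigma d^{-m}$ sets
\[
Q_i=w_i\Psi_i\big(Y_i\times(0,1)\big),\qquad c_\sigma d\le w_i\le2d,
\]
where $Y_i\subset[-1,1]^m$ is measurable and $\Psi_i$ is a two-sided chart of size $(R,1)$ and distortion $\delta$ for $w_i^{-1}\Omega_d$.
\end{lemma}
\begin{proof}
By compactness,
\begin{equation}\label{transv}
F+|\partial_sF|\ge c_\sigma\quad\text{on }\overline\omega\setminus(\Gamma_\sigma\times\R).
\end{equation}
Let the segment $\{p_0\}\times(s_0,s_1)$ be a component of the fiber of $\omega$ over $p_0\notin\Gamma_\sigma$. Then $\partial_sF\ge c_\sigma$ at $s_0$ and $\partial_sF\le-c_\sigma$ at $s_1$, so the length of the segment is bounded below. Moreover, $F\ge c_\sigma$ at its critical points on the segment. By the implicit function theorem, $s_0$ and $s_1$ extend to functions on a ball of radius $c_\sigma$ about $p_0$, with $C^3$ norms at most $C_\sigma$, such that $F=0$ on their graphs and $F>0$ between them. The sheet between the graphs lies in $\omega$, and the graphs lie in $\partial\omega$.

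The part of this sheet over the ball of half the radius contains a $c_\sigma$-neighborhood of the midpoint of the segment. It also contains every segment whose midpoint it contains. Hence $C_\sigma$ such half-sheets cover all segments over $\Gamma\setminus\Gamma_\sigma$. Cut their bases into pieces of diameter at most $c_\sigma d$, and discard repeated segments and those over $\Gamma_\sigma$. This gives the partition.

Pick a point $p_i$ in the base of a piece and let $w_i=d\,(s_1-s_0)(p_i)$. Let $\pi_i$ parametrize $\Gamma$ as a graph over its tangent plane at $p_i$, with $\pi_i(0)=p_i$. Set
\[
w_i\Psi_i(y,z)=p+d\big((1-z)s_0(p)+zs_1(p)\big)\bn(p),\qquad p=\pi_i(w_iy).
\]
As $d\to0$, the matrix $\nabla\Psi_i$ differs by $O(d)$ in $C^2([-R,R]^m\times[0,1])$ from the orthogonal matrix $(\nabla\pi_i(0),\bn(p_i))$, uniformly in $i$. So $\Psi_i$ is the required chart.
\end{proof}

The slab satisfies \eqref{Polya} with a margin. Separation of variables gives
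\begin{equation}\label{slab}
\int_0^1K_\Sigma[f](y,z)\,dz=-\int_0^\infty f'(r)\cR(r)\,dr,
\end{equation}
where
\[
\cR(r)=W_m\sum_j(r^2-\pi^2j^2)_+^{m/2}-W_Nr^N .
\]
The sum is over $j\ge1$ for $\cR^-$ and over $j\ge0$ for $\cR^+$.

\begin{lemma}\label{L_slab}
The functions $r^{-m}\cR^\pm(r)$ are bounded and uniformly continuous on $(0,\infty)$, and $\pm\cR^\pm(r)\ge c\,r^m\min\{1,r\}$ with $c=c(N)>0$.
\end{lemma}
\begin{proof}
Let $h(x)=(1-x^2)_+^{m/2}$, so that $|h'|$ is a probability density on $(0,1)$. We have $\sum_{j\ge1}h(\pi j/r)=\int_0^1\lfloor rx/\pi\rfloor\,|h'|\,dx$ and $W_m\int_0^1h=\pi W_N$. Hence
\[
\cR^-=-W_mr^mS,\qquad \cR^+=W_mr^m(1-S),\qquad S(r)=\int_0^1\{rx/\pi\}\,|h'(x)|\,dx,
\]
where $\{\cdot\}$ is the fractional part. The function $S$ is continuous, takes values in $(0,1)$, and is a multiple of $r$ for $r\le\pi$. It tends to $\frac12$ as $r\to\infty$, since $\{rx/\pi\}$ tends weakly-$*$ to its mean value. The assertions follow.
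\end{proof}

\section{A model problem on a torus}\label{s_torus}
Let $Z=(\R/2\pi\Z)^m\times(\R/2\ell\Z)$ with $0<\ell\le4$. Consider a real symmetric matrix $a$ and a real function $\varrho$ on $Z$ such that
\[
\|a-\bI\|_{W^{1,\infty}}+\|\varrho-1\|_{W^{1,\infty}}\le\eps\le\eps_0,
\]
where $\eps_0=\eps_0(N)$ is small. In this section $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the complex space $L^2(Z,\varrho\,dx)$, and $\|\cdot\|_{\rm tr}$ is the trace norm. The operator $P\ge0$, with eigenpairs $(\lambda_k,u_k)$, is defined by $(Pu,Pv)=\int a\nabla u\cdot\nabla\bar v\,dx$. We write $D=-i\nabla$ and, for $\lambda\ge1$,
\[
q_\lambda(u,v)=(Pu,Pv)-\lambda^2(u,v),\qquad \|v\|_\lambda=\|v\|+\lambda^{-1}\|\nabla v\| .
\]
Fix $\theta\in C_0^\infty(-2,2)$ with $0\le\theta\le1$ and $\theta=1$ on $[-1,1]$.

For $0\le w\le1$ let $V(\lambda,w)$ be the span of the $u_k$ with $|\lambda_k-\lambda|\le w$. Every $u\in V(\lambda,w)$ satisfies $\|u\|_\lambda\le C\|u\|$ and $|q_\lambda(u,v)|\le3w\lambda\|u\|\|v\|$. We record two consequences.

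First, a change of variables shows that $q_\lambda(u(\cdot+h/\lambda),v)$ and $q_\lambda(u,v(\cdot-h/\lambda))$ differ by at most $C\eps|h|\lambda\|u\|\|v\|_\lambda$. If $b(\xi)=\int e^{i\xi\cdot h}d\beta(h)$, then integration in $h$ gives
\begin{equation}\label{quasi}
|q_\lambda(b(D/\lambda)u,v)|\le C\lambda\|u\|\|v\|_\lambda\int(w+\eps|h|)\,d|\beta|(h).
\end{equation}

Second, let $u^\sharp$ be the part of the Fourier series of $u$ with frequencies $\zeta$ satisfying $||\zeta|-\lambda|\ge\lambda/4$. The function $v=(|D/\lambda|^2-1)^{-1}u^\sharp$ has $\|v\|_\lambda\le C\|u^\sharp\|$. Replacing $(a,\varrho)$ by $(\bI,1)$ changes $q_\lambda(u,v)$ by at most $C\eps\lambda^2\|u\|\|v\|_\lambda$ and turns it into $\lambda^2\int|u^\sharp|^2dx$. Therefore
\begin{equation}\label{ellip}
\|u^\sharp\|\le C(w+\eps)\|u\| .
\end{equation}

The next lemma bounds the number of eigenvalues in a unit window. It also shows that few eigenfunctions have small momentum in the direction $x_1$.

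\begin{lemma}\label{L_count}
For all $\lambda\ge0$,
\begin{equation}\label{count}
\#\{k:|\lambda_k-\lambda|\le1\}\le C(1+\lambda)^m .
\end{equation}
If $\lambda\ge2$, $\lambda^{-1}\le\eta\le1$ and $\Theta=\theta(D_1/(\eta\lambda))$, then
\begin{equation}\label{slow}
\sum_{|\lambda_k-\lambda|\le1}\|\Theta u_k\|\le C\lambda^m(\eta^{1/3}+\eps/\eta).
\end{equation}
The constants depend only on $N$.
\end{lemma}
\begin{proof}
Let $c_*=1/(2\sqrt N)$. Choose smooth functions $b_{j,\pm}$, $1\le j\le N$, with compact support in $\{|\xi|<2,\ \pm\xi_j>c_*\}$, whose sum equals one for $\frac34\le|\xi|\le\frac54$. Let $\lambda\ge1$, $u\in V(\lambda,w)$ and $v=b_{j,\pm}(D/\lambda)u$.

Suppose that $v$ vanishes on $\{x_j=0\}$. Then $x_jv\in H^1(Z)$, where $x_j$ runs over one period starting at zero, and $\|x_jv\|_\lambda\le C\|v\|$. By Parseval's identity,
\[
|\operatorname{Im}q_\lambda(v,x_jv)|=\Big|\operatorname{Im}\int(a\nabla v)_j\,\bar v\,dx\Big|\ge(c_*-C\eps)\lambda\int|v|^2dx .
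\]
Comparing with \eqref{quasi}, we get $\|v\|\le C(w+\eps)\|u\|$.

The restriction of $v$ to $\{x_j=0\}$ is a trigonometric polynomial with at most $C\lambda^m$ coefficients. So all $2N$ restrictions vanish for $u$ in a subspace of $V(\lambda,w)$ of codimension at most $C\lambda^m$. On this subspace, \eqref{ellip} gives $\|u\|\le C(w+\eps)\|u\|$. For small fixed $w$ and $\eps_0$ the subspace is trivial, whence $\dim V(\lambda,w)\le C\lambda^m$. The number of $\lambda_k\le1$ is bounded by comparison with the flat torus. This proves \eqref{count}.

Now repeat the argument with $v=b_{j,\pm}(D/\lambda)\Theta u$. The measure $\beta$ in \eqref{quasi} has bounded total variation, and its first moment is at most $C/\eta$. The number of coefficients is at most $C\eta\lambda^m$. For $j\ne1$ this holds because $|\zeta_1|\le2\eta\lambda$. For $j=1$ it holds because $v=0$ unless $2\eta>c_*$. Hence $\|\Theta u\|\le C(w+\eps/\eta)\|u\|$ on a subspace of codimension at most $C\eta\lambda^m$. Computing the Hilbert--Schmidt norm of $\Theta$ on $V(\lambda,w)$ in a basis adapted to this subspace, we find
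\[
\sum_{|\lambda_k-\lambda|\le w}\|\Theta u_k\|^2\le C\eta\lambda^m+C(w+\eps/\eta)^2\dim V(\lambda,w).
\]
The same bound holds, with the same $\Theta$, for windows centered anywhere in $[\lambda-1,\lambda+1]$. Cover this interval by $O(1/w)$ windows with bounded overlap, and take $w=\eta^{1/3}$. By \eqref{count}, the sum of $\|\Theta u_k\|^2$ over the interval is at most $C\lambda^m(\eta^{1/3}+\eps/\eta)^2$. The Cauchy--Schwarz inequality and \eqref{count} give \eqref{slow}.
\end{proof}

By \eqref{count}, the trace norm of $\varphi(P-\lambda)$ is $O(\lambda^m)$ for any Schwartz function $\varphi$. We now show that cancellation occurs when $\hat\varphi$ vanishes near zero. The reason is that multiplication by $E=e^{ix_1}$ shifts a frequency near $\lambda$ by approximately $D_1/\lambda$. From now on $\gamma=1/15$.

\begin{lemma}\label{L_cancel}
Let $\hat\varphi$ be smooth and supported in $\{\frac14\le|s|\le1\}$. Let $M$ be an operator of norm at most one which commutes with $E$. Then
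\[
|\Tr\big(M\varphi(P-\lambda)\big)|\le C\lambda^m(\eps+\lambda^{-1})^{\gamma}\qquad\text{for }\lambda\ge1,
\]
where $C$ depends only on $N$ and on bounds for finitely many derivatives of $\hat\varphi$.
\end{lemma}
\begin{proof}
Put $\delta=\eps+\lambda^{-1}$, $\eta=\delta^{3\gamma}$ and $L=\delta^{-4\gamma}$. In view of \eqref{count} we may assume that $\delta$ is small, so that $\lambda^{-1}\le\eta\le\frac12$ and $L\le\lambda/2$. Write $\xi=D_1/\lambda$ and
\[
b(\sigma)=\theta(\sigma/2)-\theta(\sigma/\eta),\qquad p(s,\sigma)=\frac{\hat\varphi(s)\,b(\sigma)}{e^{is\sigma}-1}.
\]
On the support of $p$ we have $\eta/4\le|s\sigma|\le4$. Hence $|\partial_s^jp|\le C_j/\eta$ and $|\partial_\sigma p|\le C/\eta^2$. Define
\[
A=\int p(s,\xi)\,e^{is(P-\lambda)}ds,\qquad \cE=E^*AE-A-b(\xi)\varphi(P-\lambda).
\]
Integration by parts in $s$ gives
\begin{equation}\label{Adecay}
\|Au_k\|\le C\eta^{-1}(1+|\lambda_k-\lambda|)^{-N-2}.
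\end{equation}
Since $\|B\|_{\rm tr}\le\sum_k\|Bu_k\|$ for any bounded operator $B$, the operator $A$ is of trace class. As $M$ commutes with the unitary operator $E$, we have $\Tr(ME^*AE)=\Tr(MA)$. Therefore
\begin{equation}\label{split}
|\Tr(M\varphi(P-\lambda))|\le\|(1-b(\xi))\varphi(P-\lambda)\|_{\rm tr}+\|\cE\|_{\rm tr}.
\end{equation}

We have $1-b(\xi)=\Theta+(1-\theta(\xi/2))$. In unit windows with centers in $[\lambda/2,3\lambda/2]$ we apply \eqref{slow} to the first summand, and \eqref{ellip} with $(\lambda_k,0)$ in place of $(\lambda,w)$ to the second. Elsewhere we use \eqref{count} and the decay of $\varphi$. This yields
\begin{equation}\label{aux1}
\|(1-b(\xi))\varphi(P-\lambda)\|_{\rm tr}\le C\lambda^m(\eta^{1/3}+\delta/\eta).
\end{equation}

Let $\Pi$ be the spectral projector of $P$ for $[\lambda-L,\lambda+L]$. To estimate $\cE\Pi$, fix $\tau=\lambda_k$ in this interval and let $\tilde P=E^*PE$. Consider $v=b_0(D/\tau)u_k$ with $b_0$ in a bounded subset of $C_0^\infty(\R^N)$. We expand the gradients of $Ev$ and $Ez$, and use \eqref{quasi} with $w=0$. For $z\in H^1(Z)$ this gives
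\[
|q_\tau(Ev,Ez)-2(D_1v,z)|\le|q_\tau(v,z)|+C(\eps\tau+1)\|z\|_\tau\le C\delta\tau\|z\|_\tau .
\]
Take $z=(\tilde P+\tau)^{-1}z'$. Then $\|z\|_\tau\le C\|z'\|/\tau$ and $q_\tau(Ev,Ez)=((\tilde P-\tau)v,z')$, so
\[
\|(\tilde P-\tau)v-2(\tilde P+\tau)^{-1}D_1v\|\le C\delta .
\]
In particular, $\|(\tilde P-\tau)v\|\le C$. The function $v_1=D_1v/\tau$ has the same form as $v$, and hence
\[
\|2(\tilde P+\tau)^{-1}D_1v-v_1\|=\|(\tilde P+\tau)^{-1}(\tilde P-\tau)v_1\|\le C/\tau .
\]
We conclude that $\|(\tilde P-\tau-D_1/\tau)v\|\le C\delta$.

Apply this to $v(s)=e^{isD_1/\tau}\theta(|D|/(2\tau))u_k$ with $|s|\le1$. It follows that the derivative of $e^{-is(\tilde P-\tau)}v(s)$ has norm at most $C\delta$. By \eqref{ellip}, $\|v(0)-u_k\|\le C\eps$. Replacing $D_1/\tau$ by $\xi$ costs at most $CL/\lambda$. Thus
\[
\|e^{is(\tilde P-\tau)}u_k-e^{is\xi}u_k\|\le CL\delta,\qquad|s|\le1 .
\]
Since $E^*AE=\int p(s,\xi+\lambda^{-1})e^{is(\tilde P-\lambda)}ds$, we obtain
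\[
(E^*AE-A)u_k=\int p(s,\xi)(e^{is\xi}-1)e^{is(\tau-\lambda)}u_k\,ds+O(\eta^{-2}L\delta).
\]
The integral equals $b(\xi)\varphi(\tau-\lambda)u_k$. There are at most $CL\lambda^m$ such indices $k$, so
\begin{equation}\label{aux2}
\|\cE\Pi\|_{\rm tr}\le C\lambda^m\eta^{-2}L^2\delta .
\end{equation}

It remains to estimate $\cE(1-\Pi)$. We claim that $\|(P-\lambda_k)E^*u_k\|\le C$ for all $k$. This is clear if $\lambda_k<1$. If $\tau=\lambda_k\ge1$, then $q_\tau(u_k,Ez)=0$ implies $|q_\tau(E^*u_k,z)|\le C\tau\|z\|_\tau$, and the claim follows with $z=(P+\tau)^{-1}z'$. Consequently,
\[
\|(1-\Pi)E^*u_k\|\le L^{-1}\|(P-\lambda)E^*u_k\|\le CL^{-1}(1+|\lambda_k-\lambda|).
\]
Together with \eqref{Adecay} and \eqref{count}, this gives
\[
\|AE(1-\Pi)\|_{\rm tr}\le\sum_k\|Au_k\|\,\|(1-\Pi)E^*u_k\|\le C\lambda^m(\eta L)^{-1}.
\]
The operators $A(1-\Pi)$ and $b(\xi)\varphi(P-\lambda)(1-\Pi)$ obey the same bound, by \eqref{Adecay} and the decay of $\varphi$. With our choice of $\eta$ and $L$, this bound and those in \eqref{aux1} and \eqref{aux2} are all at most $C\lambda^m\delta^\gamma$. The lemma now follows from \eqref{split}.
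\end{proof}

\section{Analysis of the counting function}\label{s_count}
We first transfer Lemma~\ref{L_cancel} to a band. Let $X_\ell=(\R/2\pi\Z)^m\times[0,\ell]$ carry a metric $g$, and let $\varrho=\sqrt{\det g}$. Define $P_g$ and $K_g[f]$ as in section~\ref{s_prel}, with eigenfunctions normalized in $L^2(\varrho\,dx)$ and the same boundary condition on both faces.

\begin{lemma}\label{L_band}
Let $0<\ell_0\le\ell\le4$ and $\|g-\bI\|_{C^2}\le\eps$, where $\eps$ is small in terms of $N$ and $\ell_0$. The following assertions hold uniformly in $\ell$ and $g$.

(i) If $f$ ranges over a bounded set of Schwartz functions, then $\int|K_g[f]|\varrho\,dx\le C$, and $\int|\varrho K_g[f]-K_{\bI}[f]|\,dx\to0$ uniformly as $\eps\to0$.

(ii) If $\lambda\ge1$ and $f(r)=\varphi(r-\lambda)+\varphi(-r-\lambda)$, with $\varphi$ as in Lemma~\ref{L_cancel}, then
\[
\int|K_g[f]|\,\varrho\,dx\le C\lambda^m(\eps+\lambda^{-1})^\gamma .
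\]
\end{lemma}
\begin{proof}
(i) Conjugation by $\varrho^{1/2}$ turns $P_g$ into an operator $P_g'$ in $L^2(dx)$. The quadratic forms of $P_g'^2$ and $P_{\bI}^2$ have the same domain and differ by at most $C\eps\|u\|_{H^1}^2$. Hence $(1+P_g'^2)^{-1}-(1+P_{\bI}^2)^{-1}$ has norm $O(\eps)$. Approximating $f$ uniformly on $[0,\infty)$ by polynomials in $(1+r^2)^{-1}$, we see that $f(P_g')\to f(P_{\bI})$ in norm, uniformly in $f$. By the min--max principle, the $k$th singular values of these operators are at most $Ck^{-2}$. So they are bounded and converge in the trace norm. This norm dominates the $L^1$ norm of the diagonal of the kernel, which proves (i).

(ii) Let $(V_0(y),1)$ and $(V_1(y),1)$ be $g$-normal to the boundary at $(y,0)$ and $(y,\ell)$. The map
\[
(y,z)\mapsto\big(y+z(1-z/\ell)^2V_0(y)+(z-\ell)(z/\ell)^2V_1(y),\ z\big)
\]
is a diffeomorphism of $X_\ell$ which is $C\eps$-close to the identity in $C^2$. After pulling $g$ back, we have $\|g-\bI\|_{C^1}\le C\eps$ and $g_{jN}=0$ on the boundary for $j\le m$. Thus the conormal direction is that of $\partial_z$, as it is for the product in \eqref{product}.

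Extend $g$ to the torus $Z$ so that the reflection $\iota:z\mapsto-z$ is an isometry. The only odd coefficients are the $g_{jN}$ with $j\le m$, so the extension is Lipschitz. Section~\ref{s_torus} applies with $a=\varrho g^{-1}$. The Dirichlet and Neumann eigenfunctions on $X_\ell$ correspond to the odd and even eigenfunctions on $Z$. For a measurable function $\chi$ on $X_\ell$ with $|\chi|\le1$, extended evenly, we therefore have
\[
\int_{X_\ell}\chi\,\varphi(P^\pm_g-\lambda)(x,x)\,\varrho\,dx=\Tr\big(M\varphi(P-\lambda)\big),\qquad M=\tfrac12\chi\,(1\pm\iota^*).
\]
The operator $M$ commutes with $e^{ix_1}$. We apply Lemma~\ref{L_cancel} and take the supremum over $\chi$. Finally, $\varphi(-P_g-\lambda)$ has trace norm $O(\lambda^{-1})$, and $\langle f\rangle=O(\lambda^{m-1})$ because $\int\varphi=0$.
\end{proof}

Next we approximate the indicator function of $[-\lambda,\lambda]$. Call $G(r)=\int_r^\infty\kappa$ a \emph{step} if $\kappa$ is a real Schwartz function, $\int\kappa=1$ and $\hat\kappa$ is supported in $[-\frac12,\frac12]$. There are steps with
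\[
\underline G\le\mathbf 1_{(-\infty,0]}\le\overline G .
\]
Indeed, take any step $G$, and a Schwartz function $h\ge0$ with $h\ge1$ on $[0,1]$ and $\hat h$ supported in $[-\frac12,\frac12]$. Then use $G\mp\sum_{j\in\Z}c_jh(\cdot-j)$, where $c_j=\sup_{[j,j+1]}|G-\mathbf 1_{(-\infty,0]}|$.

Let $G$ be $\underline G$ or $\overline G$. For $0<\vartheta\le1$ define $G_\vartheta(r)=\int_r^\infty\kappa_\vartheta$ by $\hat\kappa_\vartheta(s)=\hat\kappa(\vartheta s)\theta(2s)$. Then $G_1=G$, $\int\kappa_\vartheta=1$, and the $\kappa_\vartheta$ form a bounded set of Schwartz functions. Given $\lambda>0$ and $0<t\le T$, set
\[
f_t(r)=G_{t/T}(t(r-\lambda))+G_{t/T}(t(-r-\lambda))-1 .
\]
This function has type $t$. For $t=T$ the two choices of $G$ give
\begin{equation}\label{sandwich}
\underline f_T(P)(x,x)\le e(x,\lambda)\le\overline f_T(P)(x,x).
\end{equation}
We have $-f_T'(r)=T\kappa(T(r-\lambda))-T\kappa(-T(r+\lambda))$ and $\langle f_T\rangle=-W_N\int_0^\infty f_T'r^Ndr$, so
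\begin{equation}\label{free}
|\langle f_T\rangle-W_N\lambda^N|\le CT^{-1}(\lambda+T^{-1})^m .
\end{equation}

For fixed $\Lambda$, the functions $f_t(\cdot/t)$ with $t\lambda\le\Lambda$ form a bounded set of Schwartz functions. Moreover,
\[
(f_t-f_{t/2})(r/t)=\varphi(r-t\lambda)+\varphi(-r-t\lambda),\qquad
\hat\varphi(s)=\hat\kappa(ts/T)\,\frac{\theta(4s)-\theta(2s)}{is}.
\]
These $\varphi$ satisfy the assumptions of Lemma~\ref{L_cancel} uniformly in $t$ and $T$.

\begin{lemma}\label{L_dyadic}
Assume that either

(a) $T=\frac14$ and $\Psi$ is a chart of size $(2,2)$ for $\Omega$, or

(b) $T\ge1$ and $\Psi$ is a two-sided chart of size $(4T,1)$ for $\Omega$.

\noindent Let the distortion $\delta$ be small in terms of $N$ and $T$. Set $Q_0=[-1,1]^m\times(0,1)$. Then, for $0<t\le T$ and $\Lambda\ge1$,
\begin{align}
\int_{\Psi(Q_0)}|K_\Omega[f_t-f_{t/2}]|\,dx&\le C_T\lambda^m\big(\delta t+(t\lambda)^{-1}\big)^\gamma&&\text{if }t\lambda\ge1,\label{dy1}\\
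\int_{\Psi(Q_0)}|K_\Omega[f_t]|\,dx&\le C_{T,\Lambda}\,t^{-m}&&\text{if }t\lambda\le\Lambda.\label{dy2}
\end{align}
In case (b), for fixed $T$ and $\Lambda$, and uniformly for $t\lambda\le\Lambda$,
\begin{equation}\label{dy3}
t^m\int_{Q_0}\big|\,|\det\nabla\Psi|\,K_\Omega[f_t]\circ\Psi-K_\Sigma[f_t]\,\big|\,dx\to0\quad\text{as }\delta\to0 .
\end{equation}
\end{lemma}
\begin{proof}
Let first $t\le\frac14$. By \eqref{interior}, only points of $Q_0$ within distance $\frac54t$ of the face $z=0$ contribute, and in case (b) also those near $z=1$. The two faces are treated alike. Cover the lower layer by $O(t^{-m})$ boxes $x_0+t([-\frac12,\frac12]^m\times[0,\frac54])$ with $x_0\in[-1,1]^m\times\{0\}$.

Let $B$ be either $\bI$ or the upper triangular matrix $\bI+O(\delta)$ with $B^Tg(x_0)B=\bI$. In both cases $x\mapsto t^{-1}\Psi(x_0+tBx)$ is a chart of size $(3,3)$ for $t^{-1}\Omega$. Its distortion is at most $\delta$ for the first choice of $B$, and at most $C\delta t$ for the second. In the new coordinates the box lies in $[-1,1]^m\times[0,\frac32]$.

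Replace the metric $g'$ of this chart by $\bI+\chi(y)(g'-\bI)$, where $\chi\in C_0^\infty((-3,3)^m)$ equals one on $[-\frac52,\frac52]^m$. This defines a metric on $X_3$. Unit balls centered in the box reach neither the modified region nor the face $z=3$. By the locality principle, for functions of type $1$ the kernels of $t^{-1}\Omega$ and $X_3$ agree on the diagonal over the box. Now apply Lemma~\ref{L_band} with $t\lambda$ in place of $\lambda$, and sum over the boxes. Part (ii) with the second choice of $B$ gives \eqref{dy1}. Part (i) with $B=\bI$ gives \eqref{dy2}. It also gives \eqref{dy3}, because the same construction for $\Sigma$ produces the flat metric.

If $t>\frac14$, we are in case (b). Cover $Q_0$ by $O(1)$ boxes $x_0+[-t,t]^m\times[0,1]$. The map $x\mapsto t^{-1}\Psi(x_0+tx)$ is a two-sided chart of size $(3,1/t)$ and distortion at most $CT^2\delta$. We argue as before, with $X_{1/t}$ in place of $X_3$ and $\ell_0=1/T$.
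\end{proof}

We can now estimate the spectral function locally. The first assertion below is a local $L^1$ form of Seeley's bound. The second identifies the term of order $\lambda^m$. No constant depends on the part of $\Omega$ outside the chart.

\begin{theorem}\label{ThLocal}
(i) There are $\delta_0>0$ and $C$, depending only on $N$, such that for every chart $\Psi$ of size $(2,2)$ and distortion $\delta_0$,
\[
\int_{\Psi(Q_0)}|e(x,\lambda)-W_N\lambda^N|\,dx\le C\lambda^m\qquad\text{for all }\lambda\ge1 .
\]

(ii) For every $\eps>0$ there are $R\ge1$ and $\delta>0$, depending only on $N$ and $\eps$, such that for every two-sided chart $\Psi$ of size $(R,1)$ and distortion $\delta$, and every measurable $Y\subset[-1,1]^m$,
\[
\Big|\int_{\Psi(Y\times(0,1))}\big(e(x,\lambda)-W_N\lambda^N\big)dx-|Y|\,\cR(\lambda)\Big|\le\eps\lambda^m\qquad\text{for all }\lambda\ge\eps .
\]
\end{theorem}
\begin{proof}
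Given $T$ and $\Lambda\ge1$, let $t_0$ be the largest of the numbers $2^{-j}T$, $j\ge0$, with $t_0\lambda\le\Lambda$. Then $t_0^{-1}\le\max\{T^{-1},2\lambda\}$. The difference $f_T-f_{t_0}$ is the sum, possibly empty, of $f_t-f_{t/2}$ over $t=2t_0,4t_0,\dots,T$. All these $t$ satisfy $t\lambda>\Lambda$. Summing two geometric series in \eqref{dy1}, we get
\begin{equation}\label{tele}
\int_{\Psi(Q_0)}|K_\Omega[f_T-f_{t_0}]|\,dx\le C_T\lambda^m(\delta^\gamma+\Lambda^{-\gamma}).
\end{equation}
For (i), take $T=\frac14$ and $\Lambda=1$, and combine \eqref{tele} and \eqref{dy2} with \eqref{sandwich} and \eqref{free}.

We turn to (ii). By \eqref{slab} and the formula for $f_T'$,
\[
\int_0^1K_\Sigma[f_T]\,dz=\int_{-T\lambda}^\infty\kappa(r)\,\cR(\lambda+r/T)\,dr+O(T^{-m}).
\]
By Lemma~\ref{L_slab}, this equals $\cR(\lambda)+o(1)\lambda^m$ as $T\to\infty$, uniformly in $\lambda\ge\eps$. The error in \eqref{free} is also $o(1)\lambda^m$. Fix $T\ge\max\{1,1/\eps\}$ so large that these two errors contribute at most $\frac12\eps\lambda^m$, and let $R=4T$. In view of \eqref{sandwich}, it suffices to show that for both choices of $G$
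\[
\Big|\int_{\Psi(Y\times(0,1))}K_\Omega[f_T]\,dx-\int_{Y\times(0,1)}K_\Sigma[f_T]\,dx\Big|\le\tfrac12\eps\lambda^m .
\]
The proof of \eqref{tele} applies to $\Sigma$ as well as to $\Omega$. So we can choose $\Lambda$ large and $\delta$ small such that $f_T-f_{t_0}$ contributes at most $\frac14\eps\lambda^m$. Since $t_0^{-1}\le2\lambda$, \eqref{dy3} shows that $f_{t_0}$ contributes at most $\frac14\eps\lambda^m$ after a further decrease of $\delta$.
\end{proof}

We are ready for the main result of the paper.

\begin{theorem}\label{ThMain}
Let $\Gamma\subset\R^N$, $N\ge2$, be a smooth embedded hypersurface with a unit normal field, and let $\omega$ be a profile. There are $d_0,c>0$ such that, for all $0<d<d_0$ and all $\lambda>0$, the counting functions of the domain \eqref{Omega_d} satisfy
\[
\cN^-(\lambda)\le\big(W_N|\Omega_d|\lambda^N-c\lambda^{N-1}\big)_+,\qquad
\cN^+(\lambda)\ge W_N|\Omega_d|\lambda^N+c\lambda^{N-1}.
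\]
In particular, $\Omega_d$ satisfies P\'olya's conjecture \eqref{Polya}. If $\partial\omega$ is of class $C^3$, then $d_0$ and $c$ can be chosen the same for all profiles in a $C^3$-neighborhood of $\omega$.
\end{theorem}
\begin{proof}
By Lemma~\ref{L_low} we may assume $\lambda\ge c_0/d$. We have to show that
\begin{equation}\label{goal}
\int_{\Omega_d}\psi\,dx\ge c\lambda^m,\qquad\text{where }\psi(x)=\pm\big(e^\pm(x,\lambda)-W_N\lambda^N\big).
\end{equation}
Split $\Omega_d$ into the set $\Omega_d'$ of Lemma~\ref{L_sheets} and its complement $\Omega_d''$. The number $\sigma$ will be chosen later. Let $\psi_-=\max\{-\psi,0\}$.

We start with $\Omega_d''$, where the boundary may be strongly curved. The function $F_d(x)=F(\bp(x),\phi(x)/d)$ satisfies $|\nabla^jF_d|\le Cd^{-j}$, $j\le3$, within distance $d$ of $\Omega_d$. For $x\in\Omega_d$ and a small constant $\alpha>0$, put
\[
\nu(x)=\max\{F_d(x)^{1/2},\,d|\nabla F_d(x)|\},\qquad r(x)=\alpha\,d\,\nu(x).
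\]
Fix $x$ and write $r=r(x)$. Since $\nu$ is bounded, Taylor's formula gives, on the ball $B(x,10Nr)$,
\[
|F_d-F_d(x)|\le C\alpha\,\nu(x)^2,\qquad d|\nabla F_d-\nabla F_d(x)|\le C\alpha\,\nu(x).
\]
So $r(x')\le2r$ for all $x'\in\Omega_d$ in this ball, provided $\alpha$ is small.

There are two cases. If $\nu(x)^2=F_d(x)$, then $F_d>0$ on the ball, and the ball lies in $\Omega_d$. Otherwise the function $\xi\mapsto F_d(x+r\xi)/(r|\nabla F_d(x)|)$ is positive at the origin and has a unit gradient there. Its second and third derivatives are $O(\alpha)$ on $B(0,10N)$. In both cases $\Omega_d$ contains a cone of fixed aperture with vertex $x$ and radius $r$. Hence
\begin{equation}\label{ball1}
r^m\le C\int_{B(x,r/20)\cap\Omega_d}\frac{dx'}{r(x')} .
\end{equation}

We claim that also
\begin{equation}\label{ball2}
\int_{B(x,r/4)\cap\Omega_d}\psi_-\,dx'\le C(r\lambda)^m .
\end{equation}
For $r\lambda\le1$ this follows from $\psi_-\le C\lambda^N$, which holds by \eqref{heat} and $e^+\ge0$. Let $r\lambda\ge1$. If $\dist(x,\partial\Omega_d)\ge r/2$, we use \eqref{interior}, \eqref{sandwich} and \eqref{free} with $T=r/5$. If not, we are in the second case above. In coordinates centered at the boundary point nearest to $x/r$, the set $r^{-1}\Omega_d$ is locally $\{z>h(y)\}$ with $\|h\|_{C^3}\le C\alpha$. For a small fixed $\alpha$, the map $\Psi(y,z)=(y,z+h(y))$ is a chart of size $(2,2)$ and distortion $\delta_0$. The set $\Psi(Q_0)$ contains the rescaled domain of integration, and Theorem~\ref{ThLocal}(i) gives \eqref{ball2}.

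By Vitali's covering lemma, $\Omega_d''$ is covered by balls $B(x_i,r(x_i)/4)$, $x_i\in\Omega_d''$, such that the balls $B(x_i,r(x_i)/20)$ are disjoint. For small $d$ they all project into $\Gamma_{2\sigma}$. We sum \eqref{ball2} over these balls, and use \eqref{ball1} together with $r(x')\ge\alpha dF_d(x')^{1/2}$. H\"older's inequality and \eqref{Fint} then give
\begin{equation}\label{bad}
\int_{\Omega_d''}\psi_-\,dx\le C\lambda^m\int_{\omega\cap(\Gamma_{2\sigma}\times\R)}F^{-1/2}\,dp\,ds\le C_1|\Gamma_{2\sigma}|^{1/3}\lambda^m,
\end{equation}
with $C_1$ independent of $\sigma$, $d$ and $\lambda$.

Next consider $\Omega_d'$. Let $0<\eps\le c_0c_\sigma$, and take $R$ and a small $\delta$ from Theorem~\ref{ThLocal}(ii). For small $d$, Lemma~\ref{L_sheets} provides the sets $Q_i$. We have $w_i\lambda\ge\eps$ and $|Q_i|\le2|Y_i|w_i^N$. Rescaling by $w_i$ and using Lemma~\ref{L_slab}, we obtain
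\[
\int_{Q_i}\psi\,dx\ge\pm|Y_i|\cR^\pm(w_i\lambda)-\eps(w_i\lambda)^m
\ge c|Q_i|\lambda^m\min\{w_i^{-1},\lambda\}-\eps(2d\lambda)^m .
\]
The minimum is at least $c_0/(2d)$. For small $\sigma$ and $d$ we also have $|\Omega_d'|\ge\frac12d|\omega|$. Summation over the at most $C_\sigma d^{-m}$ indices yields
\begin{equation}\label{good}
\int_{\Omega_d'}\psi\,dx\ge(c_1-C_\sigma\eps)\lambda^m,
\end{equation}
where $c_1>0$ does not depend on $\sigma$, $\eps$, $d$ or $\lambda$.

Choose first $\sigma$ with $C_1|\Gamma_{2\sigma}|^{1/3}\le c_1/4$, then $\eps$ with $C_\sigma\eps\le c_1/4$, and finally $d_0$. Then \eqref{bad} and \eqref{good} give \eqref{goal} with $c=c_1/2$.

For the last assertion let $J=1$. We perturb $F$ by a $C^3$-small function supported near $\partial\omega$, and keep the sets $\Gamma_\sigma$ of the original profile. The constants $c_0$, $c_1$, $C_1$ and the constant of Lemma~\ref{L_low} depend only on $\Gamma$, a compact set containing $\omega$, a cylinder $U\times I$ contained in $\omega$, and bounds for $\|F\|_{C^3}$ and for the integral \eqref{Fint}. Since $\nabla F\ne0$ on $\partial\omega$, these data can be chosen uniformly, and so can $\sigma$. For this $\sigma$, the bound \eqref{transv} persists with $c_\sigma/2$ in a smaller neighborhood of $F$. No other property of $F$ enters the choice of $\eps$ and $d_0$.
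\end{proof}

\section{Examples}\label{s_ex}
We list three consequences of Theorem~\ref{ThMain}. Note that \eqref{Polya} is invariant under dilations.

\medskip
\noindent{\it Example~1}. Let $\Gamma$ be any smooth closed hypersurface and $\omega=\Gamma\times(-\frac12,\frac12)$. Then both inequalities \eqref{Polya} hold for the band $\{x:\dist(x,\Gamma)<d\}$ if $d$ is small. This includes thin strips around arbitrary smooth closed curves and thin shells of any genus. It also includes thin annuli with the Neumann condition; the Dirichlet case for annuli is treated in \cite{FLPS2}.

\medskip
\noindent{\it Example~2}. Let $\Omega\subset\R^N$ be any bounded $C^3$ domain, and choose orthogonal coordinates $(y,z)\in\R^m\times\R$ arbitrarily. Taking $\Gamma=\{z=0\}$, we find that
\[
\{(y,dz):(y,z)\in\Omega\}
\]
satisfies \eqref{Polya} for all small $d$. Thus every bounded $C^3$ domain has an affine image for which P\'olya's conjecture is true. In particular, the conjecture holds for all sufficiently eccentric ellipses and sufficiently oblate spheroids. Since corners are allowed, the same conclusion applies to flattened convex polygons and simple polytopes.

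\medskip
\noindent{\it Example~3}. Let $\Omega$ be a bounded $C^3$ domain and fix a small $d$ in Example~2. The compression maps a $C^3$-neighborhood of $\Omega$ onto a $C^3$-neighborhood of the flattened domain. By the last assertion of Theorem~\ref{ThMain}, every domain in some such neighborhood satisfies \eqref{Polya}. Hence every isotopy class of bounded $C^3$ domains contains a non-empty open set on which P\'olya's conjecture holds.

\section{Conclusions}\label{s_concl}
We proved P\'olya's conjecture for a fixed $C^3$ domain, possibly with corners, compressed into a sufficiently narrow band around a hypersurface. The product structure behind the extension of \cite{OS} supplies a margin of order $\lambda^{N-1}$. The curvature of the band and the variation of its thickness perturb the individual eigenvalues too much for a direct comparison. Their effect on the remainder in Weyl's law is nevertheless small at each dyadic time scale, and these contributions are summable.

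We did not compute the threshold $d_0$, which depends on the hypersurface and on the profile. The argument relies on the explicit spectrum of the one-dimensional cross-section. It does not cover domains which collapse in several directions at the same rate.

\end{document}
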